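\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{theo}{Theorem}[section]
\newtheorem{subl}[theo]{Sublemma}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{facs}[theo]{Facts}
\newtheorem{fac}[theo]{Fact}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem*{term}{Terminology}
\newtheorem*{mres}{The main result--Finiteness of the exceptional fibres}
\newtheorem*{link}{The link to the arithmetic}
\newtheorem*{fres}{Further results}
\newtheorem*{earl}{Earlier work}
\newtheorem*{conv}{Conventions and Notation}
\theoremstyle{remark}
\newtheorem{ttt}[theo]{}
\newtheorem{rems}[theo]{Remarks}
\newtheorem{ex}[theo]{Example}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\Qb}{\overline{\mathbb Q}}
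\newcommand{\fh}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\calF}{\mathscr F}
\newcommand{\calL}{\mathscr L}
\newcommand{\calS}{\mathscr S}
\newcommand{\calT}{\mathscr T}
\newcommand{\calW}{\mathscr W}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fil}{Fil}

\title[Finiteness of real multiplication in families]{Finiteness of real multiplication in one-parameter families of $K3$ surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{$K3$ surface, real multiplication, Zilber--Pink conjecture, Runge's method}
\subjclass[2020]{14J28 primary; 11G18, 11G50, 14G35 secondary}

\begin{document}

\begin{abstract}
We prove that, in a one-parameter family of $K3$ surfaces over $\Qb$, only finitely many fibres have real multiplication by a field other than that of the generic fibre. No degeneration is required, and neither the fields nor the degrees of the points are restricted. The proof rests on a height bound, obtained by Runge's method on coverings of growing level. It also establishes the Zilber--Pink conjecture for curves over $\Qb$ in orthogonal Shimura threefolds over an arbitrary totally real field.
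\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a projective complex $K3$ surface and let $T\subset H^2(X,\Q)$ be the orthogonal complement of the divisor classes. By a theorem of Yu.\,G.\ Zarhin \cite{Za}, the Hodge endomorphisms of $T$ form a totally real field or a CM field. Usually, this field is $\Q$, and surfaces for which it is a larger totally real field are hard to find. A.-S.\ Elsenhans and J.\ Jahnel \cite{EJ} detect them by counting points over finite fields, and obtain explicit families for $\Q(\sqrt2)$ and $\Q(\sqrt5)$. More families are constructed in \cite{vGS}, and the fields that can occur are studied in \cite{BGS}.

It is shown in \cite[Theorem~1.1.b)]{EJ} that the field of the generic fibre of a family is contained in the field of every fibre. This raises the question how often the inclusion is strict. In the moduli space, the surfaces with additional real multiplication fill countably many subvarieties, each of codimension at least three. The Zilber--Pink conjecture \cite{Pi} therefore predicts that a curve meets their union in a finite set, unless it is contained in one of them. We prove this prediction for curves over $\Qb$.

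\begin{term}
We call $E=\End_{\rm Hodge}(T)$ the {\em endomorphism field\/} of $X$. The surface has {\em real multiplication (RM)\/} if $E\neq\Q$ is totally real, and {\em complex multiplication (CM)\/} if $E$ is a CM field. In the latter case, we do not require that $\dim_ET=1$. For a family, $T_t$ and $E_t$ refer to the fibre above $t$, while $T$ and $E$ refer to the generic fibre.
\end{term}

\begin{mres}
Our main result is the following.
\end{mres}

\begin{theo}[Finiteness of RM in families]\label{main}
Let $q\colon X\to B$ be a smooth and proper family of $K3$ surfaces over an irreducible curve, defined over $\Qb$. Put $n:=\dim_ET$.
\begin{enumerate}
\item[a)] There are only finitely many $t\in B(\C)$ such that $X_t$ has real multiplication by a field $E_t\neq E$.
\item[b)] Suppose that $q$ is not isotrivial, that $E$ is totally real, and that $n\geq5$. Then, for all but finitely many $t\in B(\C)$, one has
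$$E_t=E\qquad\text{and}\qquad\dim_ET_t>\tfrac{n+1}2\,.$$
\end{enumerate}
\end{theo}

\begin{coro}[A criterion for RM in families]
If infinitely many fibres of $q$ have real multiplication then so has the generic fibre. \qed
\end{coro}

\begin{ex}
In a pencil of quartic surfaces over $\Qb$ of generic geometric Picard rank one, only finitely many smooth members have RM, have CM, or are of Picard rank at least $11$.
\end{ex}

\begin{rems}
i) The bound $n\geq5$ in b) is optimal. The two families of \cite{EJ} have $n=3$. They dominate Shimura curves and thus have infinitely many CM fibres. For $n=4$, take the Kummer surfaces of the products of two generically non-isogenous, non-constant families of elliptic curves.

ii) Some related questions are not settled here. For $n\geq6$, the Zilber--Pink conjecture predicts that even $\dim_ET_t\geq n-1$ for all but finitely many $t$. Moreover, we do not treat the growth of the endomorphism field when the generic fibre has CM.
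\end{rems}

\begin{fres}
The proof applies to every curve in an orthogonal Shimura variety, cf.\ Theorem~\ref{general}. For $n=5$, it covers all unlikely intersections.
\end{fres}

\begin{theo}[Zilber--Pink for curves in orthogonal threefolds]\label{threefold}
Let $E$ be a totally real field and $V$ a quadratic space over $E$ that has signature $(2,3)$ at one real place and is negative definite at the others. Let $B$ be an irreducible curve over $\Qb$ in a Shimura variety for $\Res_{E/\Q}\SO(V)$, not contained in a proper special subvariety. Then $B$ meets the union of all special subvarieties of dimension at most one in a finite set.
\end{theo}

\begin{earl}
Most results on the Zilber--Pink conjecture for curves in Shimura varieties rely on Y.\ Andr\'e's $G$-function method \cite{An89}, applied at a point where the family degenerates. See C.\ Daw and M.\ Orr \cite{DO}. When $E\neq\Q$, the Shimura variety is compact and there is no such point. G.\ Papas \cite{Pa25} applies the method at an interior point, with bounds that depend on a number of supersingular places. Cf.\ also the conditional result in \cite{DP}. Recently, the conjecture was proven for curves over $\Qb$ in $\mathcal A_2$, in three preprints of OpenAI \cite{O1,O2,O3}, and in $Y(1)^3$, by Papas \cite{Pa26}. The result for $\mathcal A_2$ is the case of Theorem~\ref{threefold} in which $E=\Q$ and $V$ is split. Real multiplication of $K3$ type needs $n\geq6$ and does not occur there.

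The closest work is \cite{O2}. The following ideas appear in it: to compare a point with its Frobenius conjugate near an exceptional centre, the finiteness statement of Lemma~\ref{hecke}, and the degenerate position in Proposition~\ref{positions}.c). Our counting argument in Section~\ref{sec_red} follows the same pattern, too. We use no result of these preprints.
\end{earl}

\begin{link}
The core of the article is Theorem~\ref{height}, which bounds the height of an exceptional point $t$ polynomially in its degree. Fix one exceptional point $s$. At a place where $t$ is close to $s$, the cohomologies modulo $\ell$ of the two fibres are identified. The two endomorphism fields then have a relative position.

We show three things. Every position occurs at a proportional share of the places, weighted by proximity. At most places, Frobenius fixes $t$, up to a Hecke correspondence. Finally, in a suitable position, such a Frobenius would have to act as a scalar, which is impossible.

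Two features differ from \cite{O2}. For RM, the obstruction that we use is not an algebraic relation between periods, but the irreducibility of a polynomial modulo $\ell$. And the prime $\ell$ has to vary with $t$. We therefore work without $G$-functions, and apply Runge's method to coverings of growing level, with constants polynomial in the level.
\end{link}

\begin{conv}
i) We fix $\Qb\subset\C$. Heights are absolute and logarithmic, and $h_F$ is the stable Faltings height.

ii) The letter $c$ denotes a large positive constant that may change from one occurrence to the next. It depends only on the family and on data declared to be fixed. It never depends on the variable point or on the level.

iii) For a quadratic space over a finite field, $\Omega\subset\SO$ is the kernel of the spinor norm.
\end{conv}

\section{Reduction to a height bound}\label{sec_red}

\begin{ttt}[The Kuga--Satake family]\label{setting}
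Let $\calS$ be the GSpin Shimura variety, of small level, of a lattice of signature $(2,*)$. It is defined over $\Q$. It carries a polarised variation of Hodge structure $P$ of weight $0$ with $h^{1,-1}=1$, as well as the Kuga--Satake abelian scheme $A$. The first cohomology $H$ of $A$ is, fibrewise, the Clifford algebra of $P$. Left multiplication gives embeddings $P\subset\End(H)$ and $\so(P)=[P,P]\subset\End(H)$, whose $\ell$-adic realisations are defined over $\Q$. See \cite[\S3]{MP16}.

Let $B$ be a smooth irreducible affine curve and $B\to\calS$ a non-constant morphism, both over $\Qb$. For $t\in B(\C)$, let $\omega_t:=P_t^{1,-1}$ be the period line. Let $T_t\subset P_t$ be the smallest rational Hodge substructure containing it, and put $E_t:=\End_{\rm Hodge}(T_t)$. We let $E_t$ act by zero on $T_t^\perp$. Write $\fh_t\subset\so(P_t)$ for the Lie algebra of the Hodge group of $T_t$. It is that of $A_t$, too.

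The generic $T_t$ form a subvariation $V\subseteq P$, with endomorphism field $E$. {\em We assume that $E$ is totally real and that $n:=\dim_EV\geq5$.} We are free to replace $B$ by a finite covering or a dense open subset. So we may assume that $E$ acts on $V$. The polarisation is then the trace of an $E$-bilinear form $(\,,)$. We may also assume that the monodromy is unipotent at infinity and lies in the spinor kernel of $\SO(V)$. One has $E\subseteq E_t$ for every $t$. Let $\Lambda_t$ be the orthogonal complement of $T_t$ in $V_t$.

Choose a number field $K$ over which $B\to\calS$, the $\ell$-adic realisations of $V$, and the action of $E$ are defined. Let $C$ be the model of $B$ over $K$, {\em considered as a scheme over} $\Q$. Its geometric components are the conjugates of $B$, and each of them carries the same kind of structure. For a prime $\lambda$ of $E$, we write $V_\lambda$ for the integral $\lambda$-adic sheaf on $C$ and $V/\lambda$ for its reduction. We disregard the finitely many $\lambda$ at which $V_\lambda$ is not a unimodular $\mathscr O_{E,\lambda}$-lattice.
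\end{ttt}

\begin{facs}\label{facts}
\begin{enumerate}
\item[a)] {\rm\cite{Za}, \cite[Lemma~3.2]{vG}} If $E_t$ is totally real then $\fh_t=\so_{E_t}(T_t)$ and $\dim_{E_t}T_t\geq3$. Otherwise, $E_t$ is a CM field and $\fh_t=\mathfrak u_{E_t}(T_t)$.
\item[b)] {\rm\cite{De82}} For $t\in C(\Qb)$, each $\sigma\in\Gal(\Qb/\Q)$ induces isometries $\sigma\colon V_{t,\lambda}\to V_{\sigma t,\lambda}$. These induce $E$-linear isomorphisms $\Lambda_t\to\Lambda_{\sigma t}$ and $E_t\to E_{\sigma t}$, independent of $\lambda$. An open subgroup of the stabiliser of $t$ acts on $H_t\otimes\Q_\ell$ through the Mumford--Tate group.
\item[c)] {\rm\cite{An92}, \cite{We}} On each geometric component of $C$, the monodromy is Zariski dense in $\Res_{E/\Q}\SO(V)$. If $\fa$ is a squarefree ideal prime to a certain fixed integer then the monodromy group of $V/\fa$ is $\prod_{\lambda\mid\fa}\Omega(V/\lambda)$.
\end{enumerate}
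\end{facs}

\begin{defi}
The {\em type\/} of $t$ is the pair $(k,m):=([E_t:E],\,\dim_{E_t}T_t)$. We call $t$ {\em exceptional\/} if $2m\leq n+1$.
\end{defi}

As $km\leq n$, every point with $E_t\neq E$ is exceptional. Special subvarieties are defined over $\Qb$, so exceptional points are algebraic. We write $D=D(t)$ for the degree of $t$ as a closed point of $C$, and $h=h(t)\geq2$ for a Weil height attached to an ample divisor on the completion of $C$.

\begin{theo}[Finiteness of the exceptional points]\label{general}
In the situation of~\ref{setting}, the curve $B$ has only finitely many exceptional points.
\end{theo}

\begin{theo}[Height bound]\label{height}
Every exceptional point satisfies $h\leq cD^c$.
\end{theo}

We prove Theorem~\ref{height} in Section~\ref{sec_height}. In the present section, we deduce the other theorems from it. Cover $B(\C)$ by finitely many simply connected semi-algebraic cells, and trivialise the integral local systems on each of them.

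\begin{lem}[The size of the endomorphism field]\label{size}
For $t\in B(\Qb)$, the spaces $\fh_t$, $T_t$, and $E_t$ have bases whose coordinates are integers of absolute value at most $(Dh)^c$. In particular, there is a nonzero $\alpha_t\in E_t$ of the same size that generates $E_t$ over $E$ and, if $k>1$, has trace zero over $E$.
\end{lem}

\begin{proof}
One has $h_F(A_t)\leq ch$. By the endomorphism estimates of Masser and W\"ustholz \cite{MW}, cf.\ \cite{GR}, the discriminant of $\End(A_t)$ for the Rosati form is at most $(Dh)^c$. Hence $\End^0(A_t)$ has a basis of integral elements of Rosati norm at most $(Dh)^c$.

The Rosati norm is the Hodge norm. By \cite{Sch}, the latter differs from the constant norm of the cell by a factor bounded by a power of the logarithm of the distance to the punctures. This logarithm is $O(Dh)$, by Liouville's inequality. So the basis has matrix entries bounded by $(Dh)^c$.

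We claim that $\fh_t$ is the centraliser of $\End^0(A_t)$ in $\so(P_t)$. By the double centraliser theorem, that centraliser is $R\cap\so(P_t)$, where $R$ is the subalgebra of the Clifford algebra generated by $\fh_t$.

Let $E_t$ be totally real. Choose an orthogonal basis of $P_t\otimes\C$ adapted to the eigenspaces of $E_t$. Then $R\otimes\C$ lies in the span of the monomials that have even degree in each eigenspace and do not involve $T_t^\perp$. The quadratic ones among these span $\fh_t\otimes\C$.

Let $E_t$ be a CM field. Then $\End^0(A_t)$ contains $T_t^\perp$ and the centre of $\fh_t$, which consists of the purely imaginary elements of $E_t$. An element of $\so(P_t)$ commuting with both lies in $\mathfrak u_{E_t}(T_t)$. This proves the claim.

Now $T_t=\fh_tP_t$, and $E_t$ is the commutant of $\fh_t$ on $T_t$. The bounds follow by linear algebra.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}, assuming Theorem~\ref{height}]
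Let $V_\iota\subset V\otimes\C$ be the eigenspace of $E$ that contains the periods. These lie on a quadric $Q\subset\mathbf P(V_\iota)$ of dimension $n-2$.

For $t$ exceptional, $\omega_t$ lies in an eigenspace of $\alpha_t|_{V_\iota}$ of dimension $m$. If $E_t$ is totally real, this eigenspace is non-degenerate and meets $Q$ in dimension $m-2$. In the CM case, it meets $Q$ in dimension $m-1$, and $2m\leq n$. Either way, the dimension is at most $n-4$.

For a cell $\Delta$, consider the set of all $(\alpha,u)\in\End_E(V)_\R\times\Delta$ such that $\omega_u$ lies in an eigenspace of $\alpha|_{V_\iota}$ that meets $Q$ in dimension at most $n-4$. This set is definable in $\R_{\rm an,exp}$ \cite{BKT}. By Lemma~\ref{size} and Theorem~\ref{height}, the conjugates of $t$ over $K$ provide, for some cell, at least $D/c$ points of it. They have distinct $u$, and their $\alpha$ are integral of size at most $cD^c$.

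Suppose that $D$ is large. Then the counting theorem \cite[Corollary~7.2]{HP} yields a continuous path in this set whose $\alpha$-component is semi-algebraic and whose $u$-component is non-constant. The $\alpha$-component lies in a complex algebraic set of dimension at most one. Hence uncountably many periods lie in a subvariety of $Q$ of dimension at most $n-3$. By analytic continuation, all periods do. But their Zariski closure is stable under monodromy, and is therefore equal to $Q$, by Fact~\ref{facts}.c).

Thus $D$ is bounded, and so is $h$. Northcott's theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{threefold}]
After shrinking $B$ and passing to a finite covering, a family of $K3$ surfaces has a period map to some $\calS$, defined over $\Qb$ \cite[\S5]{MP15}. So Theorem~\ref{main}.b) follows from Theorem~\ref{general}.

Part a) is clear for isotrivial families. If $E$ is a CM field then no $E_t\supseteq E$ is totally real. If $E_t\supsetneqq E$ is totally real then $n\geq km\geq6$, and b) applies.

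In Theorem~\ref{threefold}, a finite covering of an open part of $B$ is as in \ref{setting}, with $n=5$. At a non-exceptional point, the Hodge group is $\Res_{E/\Q}\SO(T_t)$, with $\dim_ET_t\geq4$. Such a point lies on no special subvariety of dimension at most one.
\end{proof}

\section{Runge's method on \'etale coverings}\label{sec_runge}

In this section, $S\subset\Qb\setminus\{0\}$ is a fixed finite Galois-stable set and $U:=\mathbf A^1\setminus S$. We consider finite \'etale coverings of $U_{\Qb}$ of degree at most $d$, where $d\geq2$. The constants $c$ do not depend on the covering.

Let $w$ run through the places of $\Qb$, with $|\cdot|_w$ extending the usual absolute values on $\Q$. Let $dw$ be the measure that gives mass $[F_v:\Q_v]/[F:\Q]$ to the places above a place $v$ of a number field $F$. For $z\in U(\Qb)$, put
$$r_w(z):=\varepsilon_w\cdot\min\big(1,\min_{a\in S}|z-a|_w\big),\qquad r_w:=r_w(0).$$
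Here, $\varepsilon_w:=\frac14$ for $w\mid\infty$, $\varepsilon_w:=p^{-2d}$ for $w\mid p\leq d$, and $\varepsilon_w:=1$ otherwise. Then
\begin{equation}\label{radii}
\int\log\frac1{r_w(z)}\,dw\leq c\,(h(z)+d^2).
\end{equation}

\begin{fac}[{\cite{DR}, \cite[\S2]{Lu}}]
A finite \'etale covering of $U$ of degree at most $d$ splits into sheets over the open $w$-adic disc of radius $r_w(z)$ about $z$.
\end{fac}

At an infinite place, it clearly splits over the disc of radius $4r_w(z)$.

\begin{ttt}[Notation]
Let $\kappa\in\{1,2\}$. For $i\leq\kappa$, let $Z_i\to U$ be a connected finite \'etale covering of degree $d_i\leq d$, and let $Z$ be the product of the $Z_i$. Let $y\in Z(\Qb)$ have coordinates $z_i\in U(\Qb)\setminus\{0\}$, all of the same height $h$. Put
$$d\mu:=\log^+|1/z_1|_w\,dw.$$
This measure has total mass $h$. By (\ref{radii}), the places with $|z_1|_w\geq r_w$ have mass at most $cd^2$.

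For a set $\Sigma$ of points of $Z$ above the origin, let $\calW_\Sigma$ be the set of all $w$ such that $|z_1|_w=|z_\kappa|_w<r_w$ and $y$ lies on the sheet through a point of $\Sigma$.

On $Z_i$, choose $d_i$ regular functions that are linearly independent over $\Qb(z)$ and integral over $\Z[z]$. Multiply them by $z^a$, for $0\leq a\leq N$. For $\kappa=2$, form the products of one such function from each factor. This gives a basis of a space $\calF_N$ of dimension $\prod_id_i(N+1)$. For $\Phi\in\calF_N$, let $|\Phi|_w$ be the maximum of the absolute values of its coordinates and $h(\Phi):=\int\log|\Phi|_w\,dw$.

We shall let $N\to\infty$. Terms written $O(1)$ or $o(N)$ may depend on everything except $N$. In this way, the heights of the equations of $Z$ never enter.
\end{ttt}

\begin{lem}[Auxiliary functions]\label{aux}
Let $0<\eta<1$, let $N$ be large, and let $N\leq M\leq dN$. Suppose that vanishing to order $M$ on $\Sigma$ imposes at most $(1-\eta)\dim\calF_N$ linear conditions. Then some nonzero $\Phi\in\calF_N$ vanishes to order $M$ on $\Sigma$ and has $h(\Phi)\leq cd^2M/\eta$. If $\Phi$ has multiplicity $j\leq M$ at $y$ then
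$$(M-j)\,\mu(\calW_\Sigma)\leq(\kappa N+cj)\,h+cd^2M/\eta+o(N).$$
\end{lem}

\begin{proof}
By integrality, every $\Phi\in\calF_N$ satisfies, at all $w$-adic points of $Z$,
\begin{equation}\label{sup}
|\Phi(\cdot)|_w\leq\beta_w\,|\Phi|_w\prod_i\max(1,|z_i(\cdot)|_w)^{N+O(1)}.
\end{equation}
Here, $\beta_w=1$ at the finite places and $\log\beta_w=o(N)$ at the infinite ones. By Cauchy's estimates and (\ref{radii}), each of the linear conditions has height at most $cd^2M$. Siegel's lemma \cite[\S2.9]{BG} yields $\Phi$. The discriminant of the field of coefficients contributes only $O(1)$.

Let $\xi\neq0$ be a Taylor coefficient of $\Phi$ at $y$ of total order $j$. At every place, Cauchy's estimates give
$$|\xi|_w\leq\beta'_w\,|\Phi|_w\prod_i\max(1,|z_i|_w)^{N+O(1)}\,r_w(z_i)^{-j},$$
where $\beta'_w=1$ at the finite places and $\log\beta'_w\leq cN$ at the infinite ones.

For $w\in\calW_\Sigma$, put $u:=|z_1|_w$. Apply the Schwarz lemma on the sheet through $y$, and then Cauchy's estimate on the polydisc of radius $u$ about $y$. This gives
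$$|\xi|_w\leq\beta'_w\,|\Phi|_w\,(u/r_w)^M\,u^{-j}.$$
The assertion now follows from the product formula for $\xi$ and (\ref{radii}).
\end{proof}

The next result is a version of Weil's decomposition theorem, cf.\ \cite{Bo}. What matters for us is the dependence on $d$.

\begin{prop}[One variable]\label{one}
Let $\kappa=1$ and $d=d_1$. For every point $g$ above $0$,
$$\frac h{2d}-cd^5\leq\mu(\calW_{\{g\}})\leq\frac{2h}d+cd^5.$$
\end{prop}

\begin{proof}
Take $M:=\lfloor(1-\eta)dN\rfloor$. As $Z$ is connected, the norm of $\Phi$ is a nonzero polynomial in $z$. Its degree is at most $dN+O(1)$, so $j\leq\eta dN+O(1)$. Dividing by $N$ and letting $N\to\infty$, we obtain
$$(1-2\eta)\,d\,\mu(\calW_{\{g\}})\leq(1+c\eta d)\,h+cd^3/\eta.$$
For $\eta$ a small constant times $d^{-2}$, this reads $\mu(\calW_{\{g\}})\leq\frac hd(1+\frac1{2d})+cd^4$. The $d$ sets $\calW_{\{g\}}$ have total mass at least $h-cd^2$. Thus the upper bound for the other $d-1$ points gives the lower bound.
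\end{proof}

For a nonzero polynomial $F$, put $\|F\|:=\deg F+h(F)$.

\begin{prop}[Two variables]\label{two}
Let $\kappa=2$, and suppose that $Z_i\to U$ factors through a covering $B_i\to U$ of degree at most a fixed number $b$. Let $(t_1,t_2)\in B_1\times B_2$ be the image of $y$. There is a constant $c_1$ with the following property. Suppose that
$$\#\Sigma\leq\delta d_1d_2\qquad\text{and}\qquad\mu(\calW_\Sigma)>c_1(\sqrt\delta\,h+d^2).$$
\begin{enumerate}
\item[a)] Either $h\leq d^c$, or $(z_1,z_2)$ is a smooth point of an irreducible plane curve $F=0$, where $F$ involves both variables and $\|F\|\leq d^c$.
\item[b)] Let $F=0$ be any irreducible curve having $(z_1,z_2)$ as a smooth point. Let $Y\subset B_1\times B_2$ be the irreducible component of its preimage that contains $(t_1,t_2)$. If the preimage of $Y$ in $Z$ is irreducible then $h\leq d^c\|F\|$.
\end{enumerate}
\end{prop}

\begin{subl}\label{bezout}
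Let $F$ and $G$ be coprime polynomials of multiplicities $a,a'\geq1$ at $(z_1,z_2)$. Then $aa'\,h(z_1)\leq c\,\|F\|\,\|G\|$.
\end{subl}

\begin{proof}
The resultant with respect to the second variable is nonzero. Its degree and height are at most $c\|F\|\|G\|$, and it vanishes at $z_1$ to order at least $aa'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{two}]
Put $a:=b^2+2$. If $c_1$ is large, the assumptions force $d^{-2}\leq\delta\leq(3a)^{-2}$. Apply Lemma~\ref{aux} with $M:=\lfloor N/\sqrt\delta\rfloor\geq2aN$ and $\eta:=\frac13$. If $j<aN$ for arbitrarily large $N$ then $\mu(\calW_\Sigma)\leq c(\sqrt\delta h+d^2)$, which we may exclude by the choice of $c_1$.

So fix a large $N$ such that $\Phi$ has multiplicity at least $aN$ at $y$. The norm $R\in\Qb[z_1,z_2]$ of $\Phi$ is nonzero. Its degree in each variable is at most $d_1d_2(N+O(1))$, and (\ref{sup}) shows $\|R\|\leq cd^5N$.

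a) Write $R=\prod R_i^{e_i}$ with $R_i$ irreducible, of multiplicity $a_i$ at $(z_1,z_2)$. Then $\sum e_ia_i\geq N$. By Gelfond's inequality \cite[Theorem~1.6.13]{BG}, $\sum e_i\|R_i\|\leq cd^5N$. Hence $\|R_i\|\leq cd^5a_i$ for some $i$.

If $a_i\geq2$, apply Sublemma~\ref{bezout} to $R_i$ and $\partial R_i/\partial z_2$. This gives $h\leq cd^{10}$. If $a_i=1$, take $F:=R_i$. Should $F$ involve only one variable then $h\leq cd^5$.

b) Write $R=F^eR_0$ with $F\nmid R_0$. In the completed local ring at $(z_1,z_2)$, the element $F$ is prime, and $R$ is the product of the expansions of $\Phi$ at the points of $Z$ above $(z_1,z_2)$.

Let $\nu$ be the order of $\Phi$ along the preimage of $Y$. At least $d_1d_2/b^2$ of those points lie above $(t_1,t_2)$, and at each of them the expansion is exactly divisible by $F^\nu$. Thus $\nu d_1d_2/b^2\leq e$, which gives $\nu\leq b^2N+O(1)$. The expansion at $y$ alone now shows that $R_0$ has multiplicity at least $aN-\nu\geq N$. As $\|R_0\|\leq cd^5N$, Sublemma~\ref{bezout} for $F$ and $R_0$ implies the assertion.
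\end{proof}

\section{Level coverings and Hecke correspondences}\label{sec_level}

\begin{ttt}[The centre]\label{centre}
We return to the situation of \ref{setting}. Fix an exceptional point $s\in B(\Qb)$ such that $E_s$ is totally real. Choose a rational function $x$ on $C$, defined over $\Q$, whose zero divisor on the completion is reduced, is contained in $C$, and contains $s$. After removing finitely many points other than $s$, we have a finite \'etale map $x\colon C\to U$, with $U$ as in Section~\ref{sec_runge}. Let $b$ be its degree.

In this section and the next, $t\in B(\Qb)$ is a variable exceptional point with $E_t$ totally real. We take $h:=h(x(t))$, assume $h\geq2$, and form the measure $\mu$ with $z_1:=x(t)$. Put $L:=2+D+\log h$.
\end{ttt}

\begin{defi}
Let $B_1,B_2$ be geometric components of $C$, with local systems $V_1,V_2$. Let $Y\subset B_1\times B_2$ be an irreducible curve over $\Qb$ that dominates both factors. We call $Y$ a {\em Hecke curve\/} if the monodromy of its normalisation is not Zariski dense in the $E$-group $\SO(V_1)\times\SO(V_2)$.
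\end{defi}

\begin{lem}\label{hecke}
There are only finitely many Hecke curves. For each of them, there are a smooth curve $Y'$, finite over $Y$, and an $E$-linear similitude $\psi\colon V_1\to V_2$ of variations of Hodge structure on $Y'$.
\end{lem}

\begin{proof}
By Goursat's lemma, the Zariski closure of the adjoint monodromy is the graph of an isomorphism of the adjoint groups. Its differential $\so(V_1)\to\so(V_2)$ spans the space of horizontal $E$-linear maps. By the theorem of the fixed part \cite{Sch}, this space is a Hodge structure of weight $0$. It has dimension one over the totally real field $E$, so it is of type $(0,0)$.

Therefore, the isomorphism respects the Hodge cocharacters. In particular, it respects the node of the Dynkin diagram belonging to the standard representation, which excludes triality for $n=8$. By Hilbert's Theorem~90, it is induced by a similitude $\psi$ over $E$. This respects the Hodge structures and commutes with monodromy up to sign. A double covering removes the sign.

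For finiteness, let $\mathscr D_i$ be the period domain of $V_i$ and $\Gamma_i$ the monodromy group. Take the closure of the image of $B_i$ in an arithmetic quotient of $\mathscr D_i$. Let $\mathscr C_i\subset\mathscr D_i$ be the irreducible component of its preimage that contains the lifted periods. This is a closed analytic curve.

The stabiliser of $\mathscr C_i$ in $\operatorname{Aut}(\mathscr D_i)$ is a closed subgroup whose Lie algebra is normalised by $\Gamma_i$. That Lie algebra is thus an ideal in the simple algebra $\so(2,n-2)$. As $\mathscr C_i\neq\mathscr D_i$, the stabiliser is discrete. By the Schwarz lemma, $\Gamma_i\backslash\mathscr C_i$ has finite area. So $\Gamma_i$ has finite index in the stabiliser.

Each $\psi$ maps $\mathscr C_1$ onto $\mathscr C_2$. Consequently, the maps $\mathscr D_1\to\mathscr D_2$ so induced form finitely many cosets under $\Gamma_2$. Fix a transcendental point $u_1\in B_1(\C)$. The period map of $B_2$ is quasi-finite, so only finitely many points $(u_1,u_2)$ lie on Hecke curves. Every Hecke curve contains such a point, and distinct curves contain distinct points.
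\end{proof}

\begin{ttt}[Primes]\label{primes}
Fix one pair $(Y',\psi)$ for each Hecke curve. Fix an integer $N_0$, divisible by all small primes, and large enough for the following.
\begin{enumerate}
\item[i)] Over $\Z[1/N_0]$, the curve $C$ has a smooth model to which $A$, the finite \'etale map $x$, and the point $s$ extend.
\item[ii)] Away from $N_0$, each $Y'$ has a smooth model that is finite over the model of $B_1\times B_2$. Its fibres above the pairs $(s,\sigma s)$ are flat, possibly empty.
\item[iii)] Fact~\ref{facts}.c) holds away from $N_0$, and each $\psi$ identifies the lattices $V_\lambda$ for $\lambda\nmid N_0$.
\item[iv)] Proposition~\ref{noncentral} below holds, for $p\nmid N_0$, for the values of the $\psi$ at the points above the pairs $(s,\sigma s)$.
\end{enumerate}
Fix a Galois number field containing $E_s$ and square roots of the multipliers of all the $\psi$. Call a prime $\ell\nmid N_0$ {\em good\/} if it splits completely in this field and, for each $\lambda\mid\ell$, distinct eigenvalues of $\alpha_s$ on $V_s$ remain distinct modulo $\lambda$, and likewise for $\alpha_t$ on $V_t$. In particular, $\alpha_s$ and $\alpha_t$ are then non-scalar modulo $\lambda$, and the projectors to their eigenspaces are integral.

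By Lemma~\ref{size}, the last condition excludes only the divisors of an integer of size $(Dh)^c$. So the prime ideal theorem shows the following.
\begin{equation}\label{enough}
\text{For $a\in\Z\setminus\{0\}$ and $u\geq c(L+\log|a|)$, there is a good prime $\ell\nmid a$ in $[u,2u]$.}
\end{equation}
\end{ttt}

\begin{ttt}[Positions]
Let $\fa$ be a product of distinct primes of $E$ lying above good primes. Let $\calT$ be the set of the isometries $V_t/\fa\to V_s/\fa$ obtained by transport along paths in $B(\C)$. It is a torsor under $\prod_{\lambda\mid\fa}\Omega(V_s/\lambda)$. As $t$ varies, these sets form a connected Galois covering $Z\to B$, the covering {\em of level\/} $\fa$. Let $d$ be its degree over $U$.

Call a place $w$ {\em near\/} if $t$ lies on the sheet of $B\to U$ through $s$, over the disc about $0$ given in Section~\ref{sec_runge} for the degree bound $b$. Suppose in addition that $|x(t)|_w<r_w$, the radius for the degree bound $d$. Then transport along the sheet defines an element $\tau_w\in\calT$, the {\em position\/} at $w$. This construction commutes with $\Gal(\Qb/\Q)$.

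If $y\in\calT$ is a point of $Z$ above $t$ and $g$ is a point above $s$ then $y$ lies on the sheet through $g$ if and only if $\tau_w=g^{-1}y$. Thus the sets $\calW_{\{g\}}$, for $g$ above $s$, are the sets of places with a given position.
\end{ttt}

\begin{prop}[Where the mass lies]\label{mass}
Let $\theta\geq2$, and suppose that $h\geq(\theta L)^c$ for a suitable constant $c$.
\begin{enumerate}
\item[a)] Let $v$ be a place of the field of definition of $(t,\alpha_t,s,\alpha_s)$. The near places above $v$ have mass at most $h/\theta$.
\item[b)] Consider the near places $w$ whose decomposition group contains some $\sigma$ such that $(t,\sigma t)$ lies on no Hecke curve. These have mass at most $h/\theta$.
\end{enumerate}
\end{prop}

The proof needs an effective form of Goursat's lemma.

\begin{lem}\label{goursat}
Let $Y\subset B_1\times B_2$ be an irreducible curve that dominates both factors and is not a Hecke curve. Suppose that its image in $U\times U$ has degree at most $\delta$, where $\delta\geq2$. Then there is an integer $a\neq0$ with $\log|a|\leq\delta^c$ such that the following holds. If $\ell>c\delta$ is good, $\ell\nmid a$, and $\lambda\mid\ell$ then the preimage of $Y$ in the product of the two coverings of level $\lambda$ is irreducible.
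\end{lem}

\begin{proof}
{\em First step.} Small generators.

Cut $U(\C)$ along fixed disjoint rays, so that the complement is simply connected. Trivialise the integral local systems above the complement. Crossing a ray changes the trivialisation by one of finitely many matrices.

The first coordinate makes an open part $Y^\circ$ of $Y$ an unramified covering, of degree at most $c\delta$, of the plane with at most $c\delta^2$ points removed. The fundamental group of this punctured plane is generated by polygonal loops with boundedly many edges. By Schreier's lemma, $\pi_1(Y^\circ)$ is generated by lifts of products of at most $c\delta$ such loops.

The points of $Y$ whose second coordinate lies on a ray project into a real algebraic curve of degree at most $c\delta^2$ in the plane of the first coordinate. Choose the edges in general position. Then both coordinates of each generator cross the rays at most $\delta^c$ times. So the generators and their inverses act on $V_1$ and $V_2$ by integer matrices with entries at most $\exp(\delta^c)$.

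{\em Second step.} Traces.

As $Y$ is not a Hecke curve, $\so(V_1)$ and $\so(V_2)$ are non-isomorphic, absolutely irreducible representations of $\pi_1(Y^\circ)$ over $E$. The algebra generated by the monodromy on their direct sum is spanned by words of bounded length in the generators. So the two traces differ on such a word. Let $a$ be the norm of the difference, an algebraic integer in $E$.

{\em Third step.} Conclusion.

The image of $\pi_1(Y^\circ)$ in each factor $\Omega(V_i/\lambda)$ has index at most $c\delta<\ell$. It is the whole factor, because $\Omega$ is generated by unipotent elements. Suppose that the image in the product is a proper subgroup. As $\Omega$ is perfect and simple modulo its centre, the image modulo centres is then the graph of an isomorphism. By Steinberg's theorem \cite{St}, such an isomorphism over the prime field $\F_\ell$ comes from one of the adjoint algebraic groups. It preserves the traces on the Lie algebras, so $\ell\mid a$, a contradiction.
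\end{proof}

\begin{proof}[Proof of Proposition~\ref{mass}]
Let $\ell$ be good and $\lambda\mid\ell$. The covering of level $\lambda$ has degree $d\leq\ell^c$. On $\calT$, consider the function
$$I(\tau):=\Tr(\alpha_s\,\tau\alpha_t\tau^{-1})\in\F_\ell.$$
The self-adjoint operators of trace zero form an absolutely irreducible representation of $\SO(V_s/\lambda)$, and $\alpha_s,\alpha_t$ are self-adjoint and non-scalar. So $I$ is given by a non-constant polynomial function of bounded degree on $\SO$. It therefore takes each value on a proportion at most $c/\ell$ of $\calT$.

a) The places above $v$ are conjugate under the stabiliser of $(t,\alpha_t,s,\alpha_s)$. Hence $I(\tau_w)$ is the same for all those at which it is defined. By Proposition~\ref{one}, their mass is at most $ch/\ell+d^c$. Choose $\ell$ of size $c\theta L$, using (\ref{enough}).

b) The quadruple $(t,\alpha_t,s,\alpha_s)$ has at most $cD$ conjugates. Fix a conjugate $(t',\alpha_{t'},s',\alpha_{s'})$ such that $(t,t')$ is on no Hecke curve. Let $\calW$ be the set of the near places whose decomposition group contains some $\sigma$ that produces this conjugate. It suffices to show that $\mu(\calW)\leq h/\theta'$, for $\theta':=cD\theta$. Assume the contrary.

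Let $Z_1,Z_2$ be the coverings of level $\lambda$ for the centres $s,s'$. Define the positions $\tau'_w$ and the function $I'$ for the conjugate data. If $w\in\calW$ then $|x(t')|_w=|x(t)|_w$. Moreover, $\tau'_w=\sigma\tau_w\sigma^{-1}$ whenever $\tau_w$ is defined. Thus
$$I(\tau_w)=I'(\tau'_w).$$
Consequently, $\calW$ is contained in some $\calW_\Sigma$ with $\#\Sigma\leq(c/\ell)d_1d_2$, up to mass $cd^2$. So the assumptions of Proposition~\ref{two} hold for {\em every\/} good $\ell$ with $c\theta'^2\leq\ell$ and $\ell^c\leq h$.

We apply this twice. By (\ref{enough}), there is such a prime $\ell\leq(\theta L)^c$. Proposition~\ref{two}.a) gives a polynomial $F$ with $\|F\|\leq(\theta L)^c$, and thereby a curve $Y$ through $(t,t')$. This is not a Hecke curve. By Lemma~\ref{goursat} and (\ref{enough}), there is a second prime, again at most $(\theta L)^c$, at whose level the preimage of $Y$ is irreducible. Proposition~\ref{two}.b) now gives $h\leq(\theta L)^c$. This is a contradiction if the exponent in the assumption is large enough.
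\end{proof}

\section{Frobenius and the relative position of two fibres}\label{sec_frob}

The first result concerns the fixed point $s$ alone.

\begin{prop}[Frobenius is not a scalar]\label{noncentral}
Let $s'$ be a conjugate of $s$, and let $\psi\colon V_s\to V_{s'}$ be an $E$-linear Hodge similitude. For all but finitely many primes $p$, the following holds. Let $w\mid p$, let $\sigma\in\Gal(\Qb/\Q)$ be a Frobenius element at $w$ with $\sigma s=s'$, and let $\ell\neq p$. Then $\psi^{-1}\sigma$ does not act on $T_s\otimes\Q_\ell$ as an element of $E\otimes\Q_\ell$.
\end{prop}

\begin{proof}
Conjugation by $\psi$ identifies $\fh_s$ with $\fh_{s'}$. Then $P_s$ and $P_{s'}$ are isomorphic modules, each being the sum of $T_s$ and a trivial module. The weights of the Clifford algebra are determined by those of $P$. So there is an isomorphism of modules $\Psi\colon H_s\to H_{s'}$, over $\C$ and hence over $\Q$. The Hodge structures are given by corresponding elements of $\fh_s\otimes\R$ and $\fh_{s'}\otimes\R$. Thus $\Psi$ is an isomorphism of Hodge structures.

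Fix a Galois number field over which the conjugates of $A_s$ and all homomorphisms between them are defined. Let $p$ be unramified in it, and of good reduction for these abelian varieties.

Suppose that the assertion fails at $w\mid p$. Then $\Psi^{-1}\sigma$ commutes with $\fh_s$ on $H_s\otimes\Q_\ell$, so it lies in $\End^0(A_s)\otimes\Q_\ell$. On the reductions, $\sigma$ is the inverse of the pull-back by the relative Frobenius isogeny
$$\mathrm{Fr}\colon\overline A_s\to\overline A_s^{(p)}=\overline A_{s'}.$$
Therefore $\mathrm{Fr}$ lies in the subspace $\Hom^0(A_s,A_{s'})\otimes\Q_\ell$ of $\Hom^0(\overline A_s,\overline A_{s'})\otimes\Q_\ell$. Being rational, it is the reduction of an element of $\Hom^0(A_s,A_{s'})$.

Identify the crystalline cohomology of $\overline A_s$ with the de Rham cohomology of $A_s$, functorially \cite{BO}. Since $\mathrm{Fr}$ lifts, the crystalline Frobenius $\varphi$ preserves $\Fil^1\otimes\Q$. But $\varphi$ is always divisible by $p$ on the direct summand $\Fil^1$. Hence $\varphi(\Fil^1)\subseteq p\Fil^1$, and $\overline A_s$ has the slope $1$.

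On the other hand, composing conjugates of the lift shows that the Frobenius endomorphism $\pi$ of $\overline A_s$ lifts to $\End^0(A_s)$. So $\pi$ commutes with the Hodge group, which is semisimple by Fact~\ref{facts}.a). By Fact~\ref{facts}.b), a power of $\pi$ lies in the Mumford--Tate group. A further power is then a scalar. Thus all slopes are $\frac12$, a contradiction.
\end{proof}

Now suppose that $s$ and $t$ have the same type $(k,m)$. Let $\lambda$ lie above a good prime $\ell$. Identify the lattices $V_{t,\lambda}$ and $V_{s,\lambda}$ by an arbitrary isometry, and call its reduction modulo $\lambda$ the position. An isometry $\gamma$ of this lattice is said to be {\em compatible\/} if it preserves $T_s$ and $T_t$, and conjugation by $\gamma$ induces automorphisms of the fields $E_s$ and $E_t$ over $E$.

\begin{prop}[Rigid positions]\label{positions}
There are $\tau_1,\tau_2\in\calT$ with the following properties.
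\begin{enumerate}
\item[a)] Let $2m\leq n$. In position $\tau_1$, every compatible isometry is $\pm1$ on $T_s$, unless $k=2$, $n=2m$, and it anticommutes with both $\alpha_s$ and $\alpha_t$.
\item[b)] Let $k=2$ and $n=2m$. In position $\tau_2$, no isometry anticommutes with both $\alpha_s$ and $\alpha_t$.
\item[c)] Let $2m=n+1$. In position $\tau_1$, every compatible isometry is $\pm1$ on $\Lambda_s+\Lambda_t$. In position $\tau_2$, an isometry of the lattice that is the identity on $\Lambda_s+\Lambda_t$ is the identity.
\end{enumerate}
\end{prop}

\begin{lem}\label{compress}
Let $W$ be a non-degenerate quadratic space of dimension $n$ over $\F_\ell$, where $\ell\geq c$. Let $e$ be the orthogonal projector onto a non-degenerate subspace $W_1$ of dimension $r\geq2$. Let $\alpha$ be a semisimple self-adjoint operator having, over $\overline\F_\ell$, two distinct eigenvalues of multiplicity at least $r$. For $g\in\SO(W)$, put $G(g):=e\,g\alpha g^{-1}|_{W_1}$.
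\begin{enumerate}
\item[i)] For a proportion at least $\frac1{2r}$ of all $g$, the characteristic polynomial of $G(g)$ is irreducible.
\item[ii)] Suppose that $n=2r$ and that $\alpha^2=\delta$ is a scalar. Then some $G(g)$ has a simple eigenvalue $u\in\F_\ell$ such that $\delta-u^2$ is a non-square.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the following two \'etale coverings of suitable open subsets of $\SO(W)$. The first orders the eigenvalues of $G(g)$. The second, in case ii), chooses an eigenvalue $u$ and a square root of $\nu(\delta-u^2)$, for a fixed non-square $\nu$. We claim that both are geometrically connected.

They are defined by equations of bounded degree. So, granting the claim, we may apply the Lang--Weil estimates \cite{LW} to the twist of the first by an $r$-cycle, and to the second. This gives the proportion $\frac1r+O(\ell^{-1/2})$ in i), and a rational point in ii).

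Over $\overline\F_\ell$, we may assume that $W_1$ lies in the eigenspace of one eigenvalue $a_1$. Choose a non-degenerate subspace $W_2$ of dimension $r$ in the eigenspace of another, $a_2$. Take orthonormal bases $(v_j)$ of $W_1$ and $(v'_j)$ of $W_2$. Let $\varrho(\vartheta)$ be the product of the rotations by $\vartheta_j\in\SO_2$ in the planes $\langle v_j,v_j'\rangle$. For $g_1,g_2\in\SO(W_1)\times\SO(W_2)$, the eigenvalues of $G(g_1\varrho(\vartheta)g_2)$ are
$$u_j=a_1\cos^2\vartheta_j+a_2\sin^2\vartheta_j.$$
In case ii), one has $\delta-u_j^2=\delta\sin^22\vartheta_j$. Thus an open part of the irreducible variety of triples $(g_1,\vartheta,g_2)$ maps to either covering.

Conjugating $\varrho(\vartheta)$ by signed permutation matrices in $\SO(W_1)\times\SO(W_2)$, one can permute the $\vartheta_j$ arbitrarily and change the signs of any two of them. So the image contains a whole fibre. The base being irreducible, the claim follows.
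\end{proof}

\begin{proof}[Proof of Proposition~\ref{positions}]
As $\ell$ splits in $E_s$, the lattice is an orthogonal sum $W_1\oplus\dots\oplus W_k\oplus\Lambda_s$, where the $W_i$ are the eigenspaces of $E_s$, of rank $m$. Let $e_i$ be the projector onto $W_i$. Let $f_1,\dots,f_k$ be the analogous projectors for $t$, defined over an unramified extension.

The conditions below are unchanged when the position is composed with an isometry of $W_1/\lambda$. These isometries represent every determinant and every spinor norm. So it is enough to find positions among all isometries, rather than in $\calT$. We fix one isometry and parametrise positions by $g\in\SO(V_s/\lambda)$.

We shall use the following remark twice. Let $G$ be a self-adjoint operator on a unimodular $\Z_\ell$-lattice, whose characteristic polynomial is irreducible modulo $\ell$. Then its commutant is the domain $\Z_\ell[G]$, which consists of self-adjoint operators. An isometry commuting with $G$ therefore has square $1$, and equals $\pm1$.

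a) We require that, modulo $\lambda$,
\begin{enumerate}
\item[(1)] $e_1\alpha_t|_{W_1}$ has an irreducible characteristic polynomial;
\item[(2)] $e_i\alpha_t\colon W_1\to W_i$ is invertible for $2\leq i\leq k$;
\item[(3)] $\Tr(e_1f_1)\neq\Tr(e_if_j)$ for all $(i,j)\neq(1,1)$, except for $(2,2)$ when $k=2$ and $n=2m$.
\end{enumerate}
By Lemma~\ref{compress}.i), condition (1) holds for a proportion at least $\frac1{2m}$ of all $g$. Conditions (2) and (3) require the non-vanishing of polynomials of bounded degree. So it suffices to see that none of these vanishes identically on $\SO$ over $\overline\F_\ell$.

For (2), take orthonormal bases $(v_j)$ and $(v_j')$ of two eigenspaces of $\alpha_t$, and let $W_1$ and $W_i$ be spanned by the $v_j+v_j'$ and the $v_j-v_j'$, respectively.

For (3), write a bar for the trace-free part. The difference of the two traces is the matrix coefficient attached to $\bar e_1\otimes\bar f_1-\bar e_i\otimes\bar f_j$, for an absolutely irreducible representation. It vanishes identically only if this tensor is zero. For $(i,j)\neq(1,1)$, that forces $i,j\neq1$, and $\bar e_i$ to be proportional to $\bar e_1$. Then $e_1+e_i=1$, which is the excepted case.

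Let $\tau_1$ satisfy (1)--(3), and let $\gamma$ be compatible. Conjugation by $\gamma$ sends $(e_1,f_1)$ to some $(e_i,f_j)$. By (3), either $(i,j)=(1,1)$, or we are in the excepted case and $\gamma$ anticommutes with $\alpha_s$ and $\alpha_t$. If $(i,j)=(1,1)$ then both field automorphisms fix an embedding and are thus trivial. So $\gamma$ commutes with all $e_i$ and with $\alpha_t$. By (1), it is $\pm1$ on $W_1$. By (2), it acts by the same sign on each $W_i$.

b) Here, $\alpha_t^2=\delta$ is a scalar. Choose $\tau_2$ according to Lemma~\ref{compress}.ii). By Hensel's lemma, $e_1\alpha_t|_{W_1}$ has a simple eigenvalue $u\in\Z_\ell$ such that $\delta-u^2$ is a non-square. Let $v$ be an eigenvector. It is not isotropic, as the eigenvalue is simple. For $v':=e_2\alpha_tv=\alpha_tv-uv$, one calculates
$$e_2\alpha_tv'=-uv',\qquad(v',v')=(\delta-u^2)(v,v).$$
An isometry $\gamma$ anticommuting with $\alpha_s$ interchanges $W_1$ and $W_2$. If it also anticommutes with $\alpha_t$ then $\gamma^{-1}v'\in W_1$ is an eigenvector of $e_1\alpha_t$ for the eigenvalue $u$. So it is a multiple of $v$, and $\delta-u^2$ is a square, a contradiction.

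c) Here, $k=1$, and $\Lambda_s,\Lambda_t$ have rank $m-1\geq2$. Let $e$ and $f$ be the projectors onto them. By Lemma~\ref{compress}.i), we may choose $\tau_1$ such that $ef|_{\Lambda_s}$ has an irreducible characteristic polynomial modulo $\lambda$. A compatible $\gamma$ is then $\pm1$ on $\Lambda_s$. Moreover, $f\colon\Lambda_s\to\Lambda_t$ is bijective and commutes with $\gamma$, so the sign on $\Lambda_t$ is the same.

To construct $\tau_2$, work modulo $\lambda$. Choose an isotropic vector $v\neq0$ in $T_s$, which is possible as $m\geq3$. Write $v^\perp\cap T_s=\langle v\rangle\oplus W'$ with $W'$ non-degenerate. For a non-isotropic $v'\in\Lambda_s$, the space $\Lambda':=W'\oplus\langle v+v'\rangle$ is non-degenerate, and $\Lambda_s\oplus\Lambda'=v^\perp$. Choose $(v',v')$ so that $\Lambda'$ is isometric to $\Lambda_t/\lambda$. By Witt's theorem, some position $\tau_2$ maps $\Lambda_t/\lambda$ to $\Lambda'$.

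In this position, the lattice $\Lambda_s+\Lambda_t$ equals $\tilde v^\perp$, for a primitive vector $\tilde v$ with $(\tilde v,\tilde v)\in\ell\Z_\ell$. An isometry of the lattice that is the identity on $\tilde v^\perp$ has the form $\xi\mapsto\xi+a(\xi,\tilde v)\tilde v$, where $a\in\Z_\ell$ and $a\,(2+a(\tilde v,\tilde v))=0$. Hence $a=0$.
\end{proof}

\section{The height bound}\label{sec_height}

We prove Theorem~\ref{height} separately for the two kinds of endomorphism fields.

\begin{prop}[The totally real case]
The exceptional points with $E_t$ totally real satisfy $h\leq cD^c$.
\end{prop}

\begin{proof}
There are only finitely many types. Fix one that occurs, and choose the centre $s$ in \ref{centre} of this type. Let $t$ be of the same type, and assume that $h\geq L^c$ for a sufficiently large constant $c$. We shall derive a contradiction. This suffices, since $h<(2+D+\log h)^c$ implies a bound of the required form.

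{\em First step.} The choice of a position.

By (\ref{enough}), there are distinct good primes $\ell_1,\ell_2\leq cL$. The covering of level $\ell_1\ell_2$ has degree $d\leq L^c$. Let $\tau\in\calT$ be the position whose component at each $\lambda\mid\ell_i$ is the element $\tau_i$ from Proposition~\ref{positions}. Where $\tau_2$ has not been specified, take it arbitrarily. By Proposition~\ref{one}, the near places with $\tau_w=\tau$ have mass at least $h/(4d)$.

{\em Second step.} The choice of a place.

The field of definition of $(t,\alpha_t,s,\alpha_s)$ has at most $cD$ places that are infinite or divide $N_0\ell_1\ell_2$. Apply Proposition~\ref{mass} with $\theta$ a large constant times $Dd$. We find a near place $w\mid p$ with the following properties:
\begin{enumerate}
\item[$\bullet$] $p\nmid N_0\ell_1\ell_2$ and $\tau_w=\tau$;
\item[$\bullet$] for a Frobenius element $\sigma$ at $w$, the point $(t,\sigma t)$ lies on a Hecke curve $Y$.
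\end{enumerate}

{\em Third step.} The twisted Frobenius.

The points $t$ and $s$ have the same reduction modulo $w$, and so have $\sigma t$ and $\sigma s$. For $\lambda\mid\ell_1\ell_2$, specialisation gives isometries $V_{t,\lambda}\cong V_{s,\lambda}$ and $V_{\sigma t,\lambda}\cong V_{\sigma s,\lambda}$. The first one reduces to $\tau$. They commute with $\sigma$, because $\sigma$ fixes $w$.

Let $(Y',\psi)$ belong to $Y$, and choose $y_t\in Y'$ above $(t,\sigma t)$. By \ref{primes}.ii), there is a point $y_s\in Y'$ above $(s,\sigma s)$ with the same reduction. The model of $Y'$ is smooth, so its residue discs are connected. Hence specialisation identifies $\psi_{y_t}$ with $\psi_{y_s}$. We obtain one operator
$$\gamma:=\psi_{y_s}^{-1}\,\sigma=\psi_{y_t}^{-1}\,\sigma$$
on $V_{s,\lambda}=V_{t,\lambda}$.

By Fact~\ref{facts}.b), the first description shows that $\gamma$ preserves $T_s$. It also shows that $\gamma$ induces an $E$-linear automorphism of $\Lambda_s$ and a field automorphism of $E_s$, both independent of $\lambda$. The second description shows the same for $t$. The multiplier of $\gamma$ is the square of a unit at each $\lambda\mid\ell_1\ell_2$. So $\gamma$ is a scalar multiple of a compatible isometry.

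{\em Fourth step.} Conclusion.

Suppose first that $2m\leq n$. If $k=2$ and $n=2m$, apply Proposition~\ref{positions}.b) at a prime above $\ell_2$. It shows that the automorphisms of $E_s$ and $E_t$ induced by $\gamma$ are not both non-trivial. This statement does not depend on $\lambda$. So, in every case, Proposition~\ref{positions}.a) shows that $\gamma$ is a scalar on $T_s$ at each $\lambda\mid\ell_1$.

Suppose now that $2m=n+1$. By Proposition~\ref{positions}.c) at a prime above $\ell_1$, the operator $\gamma$ acts on $\Lambda_s$ and $\Lambda_t$ by one and the same scalar $\varepsilon$. These actions are defined over $E$. So $\varepsilon\in E$, and the same statement holds at each $\lambda\mid\ell_2$. There, $\gamma/\varepsilon$ is an isometry of the lattice, and Proposition~\ref{positions}.c) gives $\gamma=\varepsilon$.

Thus $\psi_{y_s}^{-1}\sigma$ acts on $T_s\otimes\Q_\ell$ as an element of $E\otimes\Q_\ell$, for $\ell=\ell_1$ or $\ell=\ell_2$. As $p\nmid N_0$, this contradicts Proposition~\ref{noncentral}.
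\end{proof}

\begin{prop}[The CM case]
The points at which $E_t$ is a CM field satisfy $h\leq cD^c$.
\end{prop}

\begin{proof}
{\em First step.} A subvariety of small height.

The space $T_t\otimes\C$ is the sum of two isotropic subspaces $J$ and $J'$, both stable under $\fh_t$. In the Clifford algebra, $\fh_t\otimes\C$ lies in $JJ'+\C$. The product of the vectors of a basis of $J$ is therefore a common eigenvector for left multiplication by $\fh_t$. So $[\fh_t,\fh_t]$ has nonzero invariants in $H_t$.

These invariants correspond to the largest abelian subvariety $A'\subseteq A_t$ of CM type. It is defined over the field of definition of $t$. By Lemma~\ref{size}, the polarisation restricted to $A'$ has degree at most $(Dh)^c$.

By Tsimerman's theorems \cite{Ts}, a simple abelian variety with CM by a maximal order, defined over a field of degree at most $cD$, has discriminant and Faltings height at most $cD^c$. Over a field of such a degree, $A'$ is isogenous to a product of varieties of this kind. The isogeny estimates \cite{GR} then give
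\begin{equation}\label{cmheight}
h_F(A')\leq cD^c.
\end{equation}

{\em Second step.} Ampleness.

Let $\mathscr E$ be the Hodge bundle of the semi-abelian extension of $A$ to the completion $\overline B$. By the theorem of Fujita and Koll\'ar, cf.\ \cite{VZ}, it is the direct sum of an ample bundle and the bundle of a unitary local subsystem of $H\otimes\C$. As a module for $\so(V_\iota)$, the space $H\otimes\C$ is a sum of spin representations. A unitary subsystem would thus give, by Fact~\ref{facts}.c), a non-trivial finite-dimensional unitary representation of $\so(2,n-2)$. There is none, so $\mathscr E$ is ample.

{\em Third step.} Comparison of heights.

Put $r:=\dim A'$, and let $\calL$ be the ample bundle defining $h$. For some fixed $N$, the bundle $\Sym^N(\bigwedge^r\mathscr E)\otimes\calL^{-1}$ is generated by finitely many fixed global sections. Restrict differential forms from $A_t$ to $A'$. Then one of these sections gives a nonzero element $\xi$ of $(\det e^*\Omega^1_{A'})^{\otimes N}\otimes\calL_t^{-1}$, where $e$ is the zero section.

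After a fixed finite covering, $A$ extends to a semi-abelian scheme over a proper integral model of $\overline B$ \cite[\S1]{De85}. We may take the sections to be integral. Over a field of semistable reduction, $\xi$ is then integral, by the N\'eron mapping property.

At an infinite place, the sections have Hodge norm at most $(Dh)^c$, as in the proof of Lemma~\ref{size}. Restriction to $A'$ does not increase the pointwise norm of a form. The Faltings norm on $A'$ is the pointwise norm times the square root of the volume, and the volume is at most $(Dh)^c$. So $\xi$ has norm at most $(Dh)^c$. Computing the arithmetic degree by means of $\xi$, we find
$$N\,h_F(A')-h\geq-c\log(Dh).$$
Together with (\ref{cmheight}), this proves the assertion.
\end{proof}

Theorem~\ref{height} is thereby established, and with it Theorems~\ref{general}, \ref{main}, and~\ref{threefold}.

\end{document}
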